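\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\mA}{\mathcal{A}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mI}{\mathcal{I}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\mW}{\mathcal{W}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\w}{\omega}
\newcommand{\db}{\bar\partial}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\hq}{/\!\!/}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{cnd}{Condition}

\begin{document}
\title[K\"ahler structures and the symplectomorphism group]{K\"ahler structures and the homotopy type of the symplectomorphism group of rational and ruled 4-manifolds}
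\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,\w)$ be a rational or ruled symplectic 4-manifold. We compare the classifying space of $Symp(X,\w)$ with the moduli stack of complex structures for which $[\w]$ is a K\"ahler class. We prove that they are weakly homotopy equivalent for every symplectic form on a rational surface with $4\le\chi(X)\leq 11$, leaving open only the monotone form on $\CC P^2\#8\overline{\CC P^2}$. In particular, the monotone del Pezzo surfaces of degrees two and three have weakly contractible Hamiltonian groups. We prove the same equivalence for irrational ruled surfaces with any number of blow-ups, above an explicit volume threshold, and we show that this threshold is sharp.
\end{abstract}
\maketitle

\section{Introduction}

Let $(X,\w)$ be a closed symplectic manifold, and give its symplectomorphism group $Symp(X,\w)$ the $C^\infty$-topology. A family of K\"ahler manifolds with constant K\"ahler class is a symplectic fibration, so moduli of complex structures produce topology in $BSymp(X,\w)$. The question studied here is whether they produce all of it when $X$ is a rational or ruled 4-manifold.

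Write $X_k=\CC P^2\#k\overline{\CC P^2}$. For monotone forms, the homotopy type of $Symp$ is known on $S^2\times S^2$ and on $X_k$ with $k\le5$ (\cite{Gr,LP,Se,Ev}). For other forms, computations in all degrees have been made when $k\le4$ (\cite{AM,AGK,ALP,AP,AE}), and recently for equal blow-ups of total size less than one (\cite{AKP}). Most other results concern low homotopy groups or stability. J.~Li and T.-J.~Li \cite{LL} computed $\pi_1$ when $\chi(X)\le7$, by decomposing the space of almost complex structures according to its negative spheres. Li, Li and Wu \cite{LLW} computed $\pi_0$ when $c_1\cdot[\w]>0$, apart from the forms whose Lagrangian root system has type $\mathbb E$. Stability under deformation of $\w$ is studied in \cite{ALLP} and, for irrational ruled surfaces, in \cite{BL}.

\subsection{Compatible complex structures and the symplectomorphism group}
Put $u=[\w]$. Let $\mI_\w$ be the space of integrable complex structures compatible with $\w$, let $\mM_u$ be the space of complex structures for which $u$ is a K\"ahler class, and let $\Diff_u$ be the group of diffeomorphisms preserving $u$. The homotopy quotient $\mM_u\hq\Diff_u$ is the homotopy type of the moduli stack of these polarized surfaces. If $\mI_\w$ is weakly contractible, then (Lemma \ref{equiv})
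\begin{equation}\label{model}
BSymp(X,\w)\ \sim\ \mM_u\hq \Diff_u ,
\end{equation}
where $\sim$ denotes weak homotopy equivalence. Abreu, Granja and Kitchloo \cite{AGK} proved that $\mI_\w$ is weakly contractible for $S^2\times S^2$ and $X_1$, and their argument was extended to $X_2$ in \cite{ALP}.

\begin{thm}\label{main1}
Let $(X,\w)$ be a symplectic rational surface with $4\le \chi(X)\le 11$, other than $X_8$ with a monotone form. Then $\mI_\w$ is weakly contractible, and \eqref{model} holds.
\end{thm}

We do not know whether the conclusion holds for the monotone $X_8$; see Remark \ref{E8}.

\begin{cor}\label{dP}
Let $(X,\w)$ be the monotone del Pezzo surface of degree $2$ or $3$. Then $Ham(X,\w)$ is weakly contractible, and $Symp(X,\w)$ is weakly equivalent to the orbifold fundamental group of the moduli space of del Pezzo surfaces of that degree.
\end{cor}

\subsection{A sharp threshold for ruled surfaces}\label{ruledintro}
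Our second result puts no bound on $\chi(X)$. Let $X$ be an $n$-fold blow-up of an $S^2$-bundle over a surface of genus $g$, with fibre class $F$. When $g=0$ we choose $F$ as follows. On $S^2\times S^2$ it is a factor of least area. On $X_k$ we take a standard basis in which $u$ is a multiple of a reduced class $H-\sum c_iE_i$, so that $c_1\ge\dots\ge c_k>0$ and $c_1+c_2+c_3\le1$, and we put $F=H-E_1$. We set $c_i=0$ for $i>k$.

Normalize $\w$ by $u\cdot F=1$. The exceptional classes orthogonal to $F$ form $n$ pairs $E_i',\,F-E_i'$, which we label so that $a_i=u\cdot E_i'\le\frac12$. Define $\mu$ by $u^2=2\mu-\sum a_i^2$. It is the volume of $X$ before the blow-ups.

\begin{cnd}\label{star}
$\displaystyle 4\mu>\sum_{i=1}^n\varphi(a_i)$, where $\varphi(a)=\max\{a,\,2a-\tfrac13\}$.
\end{cnd}

Since $\varphi(a)-2a^2\le\frac16$, Condition \ref{star} holds whenever $u^2>n/12$.

\begin{thm}\label{main2}
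The space $\mI_\w$ is weakly contractible, and \eqref{model} holds, in each of the following cases:
\begin{itemize}
\item $g\ge2$ and Condition \ref{star} holds;
\item $g=1$, $\mu>\frac12$ and Condition \ref{star} holds;
\item $X=X_k$ with $k\ge2$ and $c_4<\frac13$, and either Condition \ref{star} holds or $k=9$.
\end{itemize}
\end{thm}

The last case includes forms with $c_1(X)\cdot[\w]\le0$, for example $n=24$, $a_i=\frac12$ and $4<\mu\le5$. In positive genus, the constant $4$ in Condition \ref{star} cannot be increased.

\begin{thm}\label{sharp}
Let $g\ge1$ and $X=(\Sigma_g\times S^2)\#12\overline{\CC P^2}$. There is a symplectic class $u_0$ with $\mu>\frac12$ and $4\mu=\sum\varphi(a_i)$ such that every neighbourhood of $u_0$ contains the class of a form $\w$ for which $\mI_\w$ is not weakly contractible.
\end{thm}

\subsection{Deforming almost complex structures to integrable ones}
Following McDuff \cite{Mc2}, we use the space $\mA_u$ of almost complex structures tamed by some symplectic form of class $u$. The task is to show that $\mM_u\subset\mA_u$ is a weak equivalence. As in \cite{AGK} we compare the two spaces along strata, and as in \cite{LL} we use the Alexander--Pontrjagin duality of \cite{Ee} to remove strata.

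In Section 2 we reduce to almost complex structures for which the ruling is a holomorphic map. Structures of this kind were used by Sikorav \cite{Si} and Siebert--Tian \cite{ST} in the symplectic isotopy problem. They are given by a family of vector fields on the fibres, and they are integrable when these fields are holomorphic.

A holomorphic vector field on $\CC P^1$ can be prescribed at three points. So a curve meeting the fibre at most three times can be kept while the structure is made integrable. In Section 3 we turn this observation into a weak equivalence, provided that the curves of non-positive area are of this kind. This is the origin of Condition \ref{star}.

The del Pezzo surface of degree two lies exactly on the threshold, and four sheets have to be controlled. In Section 4 we view it as a cubic surface with a point off the 27 lines. We construct a flow towards the integrable structures which moves the singular fibres so as to preserve any Eckardt point that the marked point approaches. The main estimate bounds the speed of the fibres by the logarithm of their separation, so they cannot collide. The theorems are proved in Section 5.

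\bigskip
\noindent{\bf List of some notations.}\\
$\bullet$ $\mA_u$: almost complex structures tamed in the class $u$. $\mM_u$: the integrable ones.\\
$\bullet$ $\mF$: fibred perturbations of a complex ruled surface. $\mH\subset\mF$: the integrable ones.\\
$\bullet$ $\mF^\circ,\ \mH^\circ$: the subsets where every curve has positive $u$-area.\\
$\bullet$ $U(\mC)$: the subset of $\mF$ where each class in $\mC$ has an irreducible representative.\\
$\bullet$ $a\lesssim b$, $a\approx b$: inequality, and equality, up to a uniform positive factor.

\section{Reduction to fibred almost complex structures}

In this section we describe $\mA_u$ in terms of curves and decompose it according to the singular fibres of the ruling. No size condition on $\w$ is needed yet.

\subsection{General facts on curves and the ruling}\label{facts}
We identify $H_2$ with $H^2$ and write $K$ for the canonical class of $\w$. An almost complex structure $J$ is \emph{tamed} if it is tamed by a symplectic form with canonical class $K$. Curves are irreducible unless we say otherwise, and a class is \emph{effective} if it is a sum of classes of curves. The \emph{degree} of a curve $C$ is $C\cdot F$. We call $C$ \emph{vertical} if its degree is zero, \emph{horizontal} if its degree is positive, and \emph{bad} if $u\cdot C\le0$. A bad curve has negative square, by the light cone lemma. By positivity of intersections, a curve of negative square is the only effective representative of its class.

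We use the following consequences of Taubes--Seiberg--Witten theory (\cite{LM,Mc1,LiLiu}; see also \cite[\S2]{Z2}).
\begin{itemize}
\item Cohomologous symplectic forms on $X$ are diffeomorphic and have the same canonical class.
\item An exceptional class has positive $u$-area and is effective for every tamed $J$.
\item A rational class in the forward cone $\{A: A^2>0,\ A\cdot F>0\}$ has a multiple which is effective for every tamed $J$.
\item If $g=0$ and $K^2\ge0$, then $-K$ is effective for every tamed $J$. If $K^2>0$, it has an effective representative through any given point.
\end{itemize}

Let $B$ be the rational class with $B\cdot F=1$ and $B^2=B\cdot E_i'=0$. Then
\[
u=B+\mu F-\sum a_iE_i',\qquad K=-2B+(2g-2)F+\sum E_i'.
\]

\begin{lma}\label{ruling}
For $J\in\mA_u$, the manifold $X$ is the disjoint union of the effective representatives of $F$. All but finitely many are embedded spheres. The others are normal crossing trees of embedded spheres of negative square.
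\end{lma}

\begin{proof}
This holds as soon as $F$ pairs non-negatively with every curve (\cite{LZ}, \cite{Z2}), which is automatic for $g\ge1$ (\cite{Z2}). For $g=0$ it suffices to show that $C\cdot F\ge0$ for every connected embedded symplectic surface $C$. If $n=0$, this is true because $F$ has an embedded representative for every tame structure.

If $n>0$, the smallest of the classes $E_i'$, say $E$, has least area among all exceptional classes, because $u$ is reduced (\cite[\S2.2]{LL}). So $E$ is embedded for every tame structure (\cite[Lemma 1.2]{Pi}). Suppose $C\cdot F<0$. Then $m=C\cdot E\ge0$. Resolving intersections with $E$ a total of $m$ times gives a connected symplectic surface of class $C+mE$ disjoint from $E$. Blowing down $E$ preserves our conventions on $u$ and $F$, so this contradicts the statement for $n-1$.
\end{proof}

\subsection{The tame cone}
For rational surfaces with $\chi\le12$, the next statement is Zhang's Nakai--Moishezon theorem \cite{Z1}. We need it in the presence of singular negative curves, so we give a proof based on Sullivan's duality \cite{Su}.

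\begin{prp}\label{NM}
A tamed $J$ lies in $\mA_u$ if and only if it has no bad curve.
\end{prp}

\begin{proof}
Suppose $J$ has no bad curve. By the Hahn--Banach theorem it suffices to prove that $u\cdot T>0$ for every non-zero closed positive current $T$. We first claim that, for every curve $C$,
\begin{equation}\label{siu}
T=aC+T',\quad\text{where $a\ge0$, and $T'$ is closed, positive, has no mass on $C$, and $T'\cdot C\ge0$.}
\end{equation}

Let $v_0:\widetilde C\to X$ be the normalization. Extend it to a smooth family of maps $v_y$, $y\in\RR^N$, such that $\partial_yv$ is everywhere surjective and $v_y$ is $J$-holomorphic near the critical points of $v_0$. This is possible because a small holomorphic disc can be moved in every direction. Averaging the currents $[v_y]$ against a bump function of width $\epsilon$ gives a smooth closed form $\tau_\epsilon$, dual to $C$ and supported within $O(\epsilon)$ of $C$.

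Let $p$ and $q$ be the complex linear and antilinear parts of $dv_y$, evaluated on a unit vector. The $J$-invariant part of the tangent bivector of $v_y$ is $p\wedge Jp-q\wedge Jq$. We have $|q|\lesssim\epsilon$, and $q=0$ near the critical points. Away from these points the averaged area measure has density $\lesssim\epsilon^{-2}$. Hence $\tau_\epsilon(\xi)\ge-M$ for every unit complex line $\xi$, with $M$ independent of $\epsilon$. Letting $\epsilon\to0$, we get $T'\cdot C\ge0$ for every closed positive $T'$ with no mass on $C$.

Near a smooth point write $C=\{w=0\}$, with $dw$ complex linear along $C$. The same computation gives $\tau_\epsilon(\xi)\ge c\epsilon^{-2}|dw|_\xi|^2-M$ on $\{|w|<c\epsilon\}$, for some $c>0$ and a larger $M$. As $T(\tau_\epsilon)$ is constant, the integral of $\epsilon^{-2}|dw|_\xi|^2$ against $T$ over this set is bounded. Let $\chi_\epsilon$ be a cutoff at scale $c\epsilon$, and let $\alpha$ be a test $1$-form in the chart. By the Cauchy--Schwarz inequality,
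\[
|T(\chi_\epsilon d\alpha)|^2=|T(d\chi_\epsilon\wedge\alpha)|^2\lesssim\|T\|(\{0<|w|<c\epsilon\})\longrightarrow0 .
\]
So the restriction of $T$ to $C$ is closed on the smooth locus. A closed current of dimension two and finite mass has no atoms, and the constancy theorem \cite[4.1.31]{Fe} now gives \eqref{siu}.

Write $u$ as a positive combination of effective classes which span $H^2(X;\RR)$. Apply \eqref{siu} to the finitely many components $C_j$ of their representatives. We get $T=\sum a_jC_j+T'$ with $u\cdot T'\ge0$. Equality forces $[T']=0$, and then $T'=0$ because $J$ is tamed. Thus $u\cdot T>0$.
\end{proof}

\subsection{The integrable locus}
An integrable $J\in\mA_u$ is a projective ruled surface with $p_g=0$, and $u$ is K\"ahler for $J$ by the Nakai--Moishezon criterion for real classes \cite{CP}. So $\mM_u$ is the set of integrable elements of $\mA_u$. We use Kuranishi's theorem in the following form (\cite{Ku}, see also \cite{Me}). A neighbourhood of $J$ in $\mM_u$ is the product of the Kuranishi space with an open set in a space of vector fields, the second factor acting by diffeomorphisms. Here the Kuranishi space is a ball in $H^1(T_X)$, since $H^2(T_X)=0$.

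\begin{lma}\label{equiv}
The space $\mI_\w$ is weakly contractible if and only if $\mM_u\subset\mA_u$ is a weak equivalence. In that case \eqref{model} holds.
\end{lma}

\begin{proof}
Let $\Omega_u$ be the space of symplectic forms of class $u$. The space of tame pairs $(\w',J)$ with $\w'\in\Omega_u$ projects by weak equivalences to $\Omega_u$ and to $\mA_u$ (\cite{Mc2}). Its subspace of K\"ahler pairs projects to $\mM_u$ with convex fibres. This projection has local sections, by Kodaira--Spencer stability and $p_g=0$, so it is a homotopy equivalence. By Moser's theorem, the K\"ahler pairs form a bundle over $\Omega_u=\Diff_u/Symp(X,\w)$ with fibre $\mI_\w$. This proves the first statement. All these maps are $\Diff_u$-equivariant, which proves the second.
\end{proof}

\subsection{Comparing two spaces along a decomposition}
Let $Y_0\subset Y$ be metrizable, locally contractible spaces. In our applications $Y_0$ is the integrable locus.

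\begin{dfn}
Let $Z\subset Y$ be locally closed.
\begin{itemize}
\item $Z$ is a {\bf stratum} if $Z\subset Y$ and $Z\cap Y_0\subset Y_0$ are locally flat of the same finite even codimension, and small normal discs of the latter are normal discs of the former. A stratum is {\bf sound} if $Z\cap Y_0\to Z$ is a weak equivalence.
\item $Z$ is {\bf balanced} if the restriction map $H^*_Z(Y;L)\to H^*_{Z\cap Y_0}(Y_0;L)$ on cohomology with supports is an isomorphism for every local system $L$ on $Y$.
\item A {\bf decomposition} of $Z$ is a finite or countable partition $Z_0,Z_1,\dots$ such that each $Z_0\cup\dots\cup Z_i$ is open in $Z$.
\end{itemize}
\end{dfn}

\begin{lma}\label{compare}
{\rm(a)} A sound stratum is balanced.

{\rm(b)} If $Z'$ is open in $Z$ and two of $Z$, $Z'$, $Z\setminus Z'$ are balanced, so is the third. A set with a decomposition into balanced sets is balanced.

{\rm(c)} If $Y$ has a decomposition into sound strata, then $Y_0\to Y$ is a weak equivalence.

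{\rm(d)} If $O\subset Y$ is open and balanced, $Y_0\to Y$ is a weak equivalence, and $Y\setminus O$ has a decomposition into strata of codimension at least $4$, then $O\cap Y_0\to O$ is a weak equivalence.
\end{lma}

\begin{proof}
(a) follows from the Thom isomorphism $H^*_Z(Y;L)\cong H^{*-c}(Z;L\otimes o)$, where $c$ is the codimension and $o$ the normal orientation system. It commutes with restriction to $Y_0$. (b) follows from the exact sequence of a triple, the five lemma and Milnor's sequence.

Removing a closed stratum of codimension at least $4$ does not change the fundamental groupoid. Putting back one of codimension $2$ kills one meridian for each of its components. So in (c) and (d) the inclusion is an equivalence on fundamental groupoids. By (a) and (b), or by assumption, it is an isomorphism on cohomology with all local coefficients. Whitehead's theorem applies.
\end{proof}

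\subsection{Decomposition of \texorpdfstring{$\mA_u$}{A} via singular fibres}
The \emph{vertical type} of $J\in\mA_u$ is the set of classes of the components of its singular fibres.

\begin{lma}\label{vertical}
The subsets of $\mA_u$ of constant vertical type are strata for $\mM_u\subset\mA_u$. They form a finite decomposition.
\end{lma}

\begin{proof}
A component $qF-\sum m_iE_i'$ satisfies $\sum m_i(m_i-1)=2-2q$ and $q>\sum a_im_i$, so there are finitely many types. In a limit, the monoid of effective vertical classes can only grow, and this monoid determines the type. This gives the decomposition.

A type is characterized by the existence of embedded spheres $V_i$ in its classes. So it defines a submanifold with normal space $\bigoplus\operatorname{coker}\db_{N_{V_i}}$ (\cite[Appendix B]{AP}). For integrable $J$, the Kuranishi space is transverse to it if $H^1(T_X)\to\bigoplus H^1(N_{V_i})$ is onto (compare \cite[\S2]{AGK}). The cokernel embeds in $H^2(T_X(-\log V))$, where $V=\bigcup V_i$. This group is dual to $H^0(\Omega^1(\log V)\otimes K)$. The latter vanishes, because on a regular fibre the bundle is an extension of $\mathcal O(-4)$ by $\mathcal O(-2)$.
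\end{proof}

Let $I$ be a complex structure on $X$ with a holomorphic ruling $\pi:X\to\Sigma$ of class $F$, whose vertical curves have positive area. Let $Q\subset\Sigma$ be the complement of small open discs around the singular values. Let $\mF$ be the Fr\'echet space of smooth sections of $\pi^*\Lambda^{0,1}\Sigma\otimes T^{vert}$ supported over $Q$. Each $f\in\mF$ defines an almost complex structure $J_f$. In holomorphic coordinates $z$ on the base and $w$ on the fibre, its curves are the fibres and the solutions of
\begin{equation}\label{CR}
\partial w/\partial\bar z=f(z,w).
\end{equation}
These are exactly the structures which agree with $I$ on the fibres and off $\pi^{-1}(Q)$, and for which $\pi$ is holomorphic. By Thurston's argument $J_f$ is tamed, locally uniformly in $f$. It is integrable exactly when $f$ lies in the subspace $\mH$ of fibrewise holomorphic sections.

Let $\mF^\circ$ be the set of $f$ with no bad curve, and put $\mH^\circ=\mH\cap\mF^\circ$. By Proposition \ref{NM}, $f\in\mF^\circ$ if and only if $J_f\in\mA_u$. In particular $\mF^\circ$ is open.

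\begin{prp}\label{normal}
Let $S$ be a stratum from Lemma \ref{vertical}, and let $D$ be a disc. Every map $(D,\partial D)\to(S,S\cap\mM_u)$ is homotopic rel boundary to a family $J_{f_\lambda}$, $\lambda\in D$. Here the data $(I_\lambda,Q_\lambda,f_\lambda)$ are continuous in $\lambda$, and $f_\lambda=0$ on $\partial D$.

Consequently, $S$ is sound if $\mH^\circ\to\mF^\circ$ is a weak equivalence for all $(I,Q)$.
\end{prp}

\begin{proof}
Let $J_\lambda$ be the family, made radially constant on a collar of $\partial D$. By isotopy extension we may work in a frame in which the union $V$ of the singular fibres is fixed. A $C^0$-small change which keeps $V$ holomorphic stays in $S$. To patch two $C^0$-close structures $J,J'$ we use $P(-P^2)^{-1/2}$, where $P=(1-\chi)J+\chi J'$ for a cutoff $\chi$. This preserves their common complex lines.

\emph{Near the nodes.} At a node of $V$ choose complex coordinates, continuous in $\lambda$, in which the branches are the axes. We require them to be $J_\lambda$-linear at the node, and holomorphic for $\lambda$ in the collar. Once the $1$-jets are fixed these conditions are convex, so local choices can be patched over $D$. Replace $J_\lambda$ by the standard structure in a small ball. Nothing changes on the collar.

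\emph{Near the components.} Identify a neighbourhood of a component $V_i$ with its complex normal bundle, complex linearly along $V_i$ and by the chosen coordinates near the nodes. Let $m_s$ be fibrewise scaling. The germs $m_s^*J_\lambda$ extend smoothly to $s=0$, and they agree with $J_\lambda$ along $V_i$ and near the nodes. The limit is defined by a real linear Cauchy--Riemann operator. Its complex linear part defines an integrable germ, which equals the limit if $J_\lambda$ is integrable. Use this germ off the collar. On the collar use $m_s^*J_\lambda$, with $s$ increasing from $0$ to $1$ towards $\partial D$. After patching, $J_\lambda$ is integrable near $V$ and unchanged on $\partial D$.

\emph{Away from $V$.} Near a singular fibre we can now contract $(-1)$-curves until it becomes smooth. So the ruling is a smooth map $\pi_\lambda:X\to\Sigma_\lambda$, holomorphic near $V$, and holomorphic everywhere for $\lambda\in\partial D$. Insert a new collar, and extend the complex structures on the base to all of $\Sigma_\lambda$, continuously in $\lambda$.

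Consider the structures which agree with $J_\lambda$ on the fibres and make $\pi_\lambda$ holomorphic. Over the regular values they form an affine space. By uniformization of the fibres, integrable ones exist locally over the base, and they can be patched by partitions of unity on the base. So there is an integrable $I_\lambda$ which equals $J_\lambda$ near $V$ and for $\lambda\in\partial D$.

Choose forms $\w_\lambda$ of class $u$ taming $J_\lambda$. In our affine space, the $\w_\lambda$-tame structures form a convex set. It contains the structure which preserves the $\w_\lambda$-orthogonal complements of the fibres. Patch this one with $J_\lambda$ near $V$ and near $\partial D$ to get $J_{f_\lambda}$. Since $J_\lambda$ and $J_{f_\lambda}$ are tamed by the same form, the Cayley transform joins them by a path which is constant where they agree. This proves the first statement.

For the second, trivialize the bundles $\mH_\lambda\subset\mF_\lambda$ over $D$. Consider the space of paths in $\mF_\lambda^\circ$ from $f_\lambda$ to $\mH_\lambda^\circ$, for all $\lambda$. It is open in a trivial bundle over $D$, so it is a Serre microfibration, and its fibres are weakly contractible. By \cite[Lemma 2.2]{We} it is a Serre fibration. The section over $\partial D$ given by the constant paths therefore extends over $D$. This compresses the family into $S\cap\mM_u$.
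\end{proof}

\section{Decomposition of \texorpdfstring{$\mF$}{F} via curves of degree at most three}

In this section $(I,Q)$ is fixed, and strata refer to the pair $\mH\subset\mF$. The vertical curves are the same for all $f\in\mF$. Since $f$ vanishes near the singular fibres, $J_f$ descends to every contraction of vertical $(-1)$-curves.

\subsection{The sets \texorpdfstring{$U(\mC)$}{U(C)}}

\begin{dfn}
A finite set $\mC$ of classes with negative square and positive degree is {\bf admissible} if its total degree is at most $3$. We write $U(\mC)$ for the set of $f\in\mF$ such that each class in $\mC$ is represented by a $J_f$-curve.
\end{dfn}

By Gromov compactness, $U(\mC)$ is locally closed. For $f\in U(\mC)$, let $C_f$ be the union of these curves and $r$ its degree. The curves may have any genus and any singularities. A regular value of $\pi$ is \emph{special} if its fibre meets $C_f$ in fewer than $r$ points. Let $U(\mC,N)$ be the subset where there are exactly $N$ special values.

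\begin{prp}\label{three}
For admissible $\mC$, the sets $U(\mC,N)$ form a finite decomposition of $U(\mC)$ into sound strata. Their codimension is at least $K\cdot A-A^2$ for each $A\in\mC$.
\end{prp}

\begin{proof}
Fix $f_0\in U(\mC,N)$ and put $C=C_{f_0}$. Contract $X$ to a $\CC P^1$-bundle $Y$. Fix $p>2$.

\smallskip
\noindent{\bf Step 1: sheets.} Near a special or singular value choose coordinates $(z,w)$ on $Y$, and put $z=t^d$ with $d$ sufficiently divisible. Then $C$ is a union of graphs $w_1(t),\dots,w_r(t)$, which we may assume finite. By \eqref{CR} and the similarity principle,
\[
w_i-w_j=t^{a_{ij}}y_{ij},\qquad y_{ij}\in W^{1,p}\ \text{ nowhere zero.}
\]
The contact orders $a_{ij}$ are winding numbers. So special values persist under perturbation, and their number is bounded in terms of $\mC$. This gives the decomposition.

At a singular value we add some fixed sheets. For each component of the fibre in $X$, take two disjoint holomorphic discs transverse to it and disjoint from $C$, and use the sheets of their images in $Y$. Any branch misses one of the two discs. Hence its contact orders with the fixed sheets determine its multiplicities at all the centres of $X\to Y$.

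\smallskip
\noindent{\bf Step 2: the equation.} We deform $C$ by $W^{1,p}$ vertical displacements $\xi=(\xi_i)$. Near the special and singular values we require $\xi$ to be equivariant for the deck group, with $(\xi_i-\xi_j)/t^{a_{ij}}\in W^{1,p}$, where $\xi=0$ on the fixed sheets. These $\xi$ are the $W^{1,p}$ sections of a rank $r$ orbifold bundle over $\Sigma$. We also move the special values by $b\in\CC^N$, using diffeomorphisms of $\Sigma$ which are translations near them. Equation \eqref{CR} becomes
\[
\Psi(\xi,b,f)=0 .
\]
The quotient $(f(z,w_i)-f(z,w_j))/t^{a_{ij}}$ is a smooth function of $(w_j,y_{ij})$, with bounds uniform in $t$. Hence $\Psi$ is a smooth map into the $L^p$ forms with values in the same bundle. Its $\xi$-derivative is a Cauchy--Riemann operator with a bounded term of order zero, so it is Fredholm.

A small solution is a $J_f$-curve with the same components, classes and contact orders as $C$, so $f\in U(\mC,N)$. Conversely, let $f\to f_0$ in $U(\mC,N)$. Then $C_f\to C$, by Gromov compactness and uniqueness. Since $N$ is constant, $C_f$ has exactly one special value near each special value of $C$, and no other. So the contact orders are unchanged. The functions $\log y_{ij}$ have bounded $\db$ and converge on a circle. They therefore converge uniformly inside it, and then in $W^{1,p}$ by the equation. Thus $\Psi^{-1}(0)$ maps homeomorphically onto a neighbourhood of $f_0$ in $U(\mC,N)$.

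Since $r\le3$, the elements of $\mH$ supported over a small generic disc in $Q$ take arbitrary values on the sheets. By unique continuation,
\begin{equation}\label{onto}
\text{the derivative of $\Psi$ in the directions of $\xi$ and $\mH$ is surjective.}
\end{equation}

\smallskip
\noindent{\bf Step 3: $U(\mC,N)$ is a stratum.} Let $(\dot\xi,\dot b,\dot f)$ be tangent to $\Psi^{-1}(0)$, and let $\dot w_i$ be the variation of the sheets at fixed $z$. Let $\widetilde C$ be the normalization of a component, with genus $\tilde g$ and class $A$. On it consider the section
\[
\eta=\dot w\,dz\otimes(\partial_z\wedge\partial_w)\quad\text{of}\quad K_{\widetilde C}\otimes\Lambda^2TX .
\]
It is bounded at the special values, because $w$ is smooth on $\widetilde C$. At a singular value, $w+\epsilon\dot\xi$ is a holomorphic family of branches with constant multiplicities. It lifts to $X$, so $\eta$ is bounded there too. Hence $\eta$ solves a real linear Cauchy--Riemann equation on $\widetilde C$, with source given by $\dot f$. By adjunction, the degree of the line bundle and the index satisfy
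\[
2\tilde g-2-K\cdot A\le A^2<0,\qquad 2(\tilde g-1-K\cdot A)\le A^2-K\cdot A .
\]

If $\dot f=0$, it follows that $\dot w=0$. Then $\dot\xi_i=\dot b\,\partial_zw_i+\bar{\dot b}\,\partial_{\bar z}w_i$ near a special value. Choose $i,j$ with $a_{ij}>0$. As $(\dot\xi_i-\dot\xi_j)/(w_i-w_j)$ is bounded, we get $\dot b\,a_{ij}/t\in L^p$. So $\dot b=0$ and $\dot\xi=0$, and the derivative of $\Psi$ in $(\xi,b)$ is injective.

By \eqref{onto}, some finite dimensional $W\subset\mH$ maps isomorphically onto its cokernel. The index is even, so $\dim W$ is even. By the implicit function theorem, each $f$ near $f_0$ has a unique small $h\in W$ with $f+h\in U(\mC,N)$. This is a local product structure which respects $\mH$. By unique continuation again, $W$ surjects onto the cokernel of the equation for $\eta$. This gives the bound on the codimension.

\smallskip
\noindent{\bf Step 4: soundness.} Let $f_\lambda$ be a disc in $U(\mC,N)$ with boundary in $\mH$. Let $\chi_\lambda$ be a cutoff on $\Sigma$, equal to $1$ near the special values and supported within distance $\delta$ of them. Replace $f_\lambda$ by $(1-s\chi_\lambda)f_\lambda$, $0\le s\le1$. This changes $\Psi(\cdot,0,f_\lambda)$ and its $\xi$-derivatives by an amount which tends to $0$ with $\delta$, uniformly in $\lambda$ and $s$.

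By \eqref{onto} and compactness, one finite dimensional $W\subset\mH$ gives surjectivity for all $\lambda$, with $b=0$. Consider the small $h\in W$ for which $\Psi(\xi,0,(1-s\chi_\lambda)f_\lambda+h)=0$ has a small solution. They form a submanifold which is $C^2$-close to one through $0$. Its point $h_{\lambda,s}$ nearest to $0$ is continuous in $(\lambda,s)$. So we obtain a homotopy of pairs, which fixes the special values and ends at $h_\lambda+f'_\lambda$. Here $h_\lambda\in\mH$, and $f'_\lambda$ vanishes near the special fibres.

Fix a Hermitian metric on the bundle of holomorphic vector fields along the fibres. Let $h'_\lambda\in\mH$ be the field of least norm, on each fibre, which agrees with $f'_\lambda$ on the curve. It is smooth and supported over $Q$. The segment from $h_\lambda+f'_\lambda$ to $h_\lambda+h'_\lambda$ keeps the curve holomorphic. It ends in $\mH$, and it stays in $\mH$ if it starts there.
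\end{proof}

\subsection{Constraints on bad curves}
For the rest of this section, $(X,\w)$ is as in Theorem \ref{main1} or Theorem \ref{main2}. When $g=0$ we also assume that $X=X_k$ with $k\ge2$ and $c_7<\frac13$.

Let $C$ be a union of distinct horizontal curves, of class $A=pB+qF-\sum m_iE_i'$. Since $E_i'$ and $F-E_i'$ are effective and vertical, $0\le m_i\le p$. Adjunction and the Riemann--Hurwitz inequality give $A^2+K\cdot A\ge p(2g-2)$, that is,
\begin{equation}\label{adj}
2(p-1)q\ge\sum m_i(m_i-1).
\end{equation}

\begin{lma}\label{degree}
Let $f\in\mF$. Under Condition \ref{star}, the bad curves of $J_f$ have total degree at most $3$. If $X=X_k$ with $k\le9$, the curves with $K\cdot C>0$ have total degree at most $2$.
\end{lma}

\begin{proof}
Let $p\ge4$. Among $p$ objects mark $m$, choose four at random, and let $m'$ be the number of marked ones chosen. For $0<a\le\frac12$,
\[
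\frac4p\Big(am-\frac{m(m-1)}{2(p-1)}\Big)=\mathbb E\Big[am'-\frac{m'(m'-1)}6\Big]\le\varphi(a).
\]
With \eqref{adj} this gives $\frac4p\,u\cdot A\ge4\mu-\sum\varphi(a_i)>0$. For the second statement, a curve with $K\cdot C>0$ is a component of the effective class $-K$, which has degree $2$.
\end{proof}

When $g=0$, let $j$ be the number of indices $i$ with $c_i=c_1$. There are three cases: $j=1$; \emph{type A}, where $j\ge2$ and $c_4<\frac13$; and \emph{type E}, where $c_4=\frac13$. In type E our assumptions give $j\in\{4,5,6\}$ and $k\le8$.

\begin{lma}\label{codim}
A bad curve $C$ satisfies $K\cdot C-C^2\ge4$, with the following exceptions when $g=0$. In type A, $C$ may be a sphere of class $E_1-E_i$ with $i\le j$. In type E, it may be a $(-2)$-sphere of degree one whose class lies in $H_2(X_j)$.
\end{lma}

\begin{proof}
An exceptional sphere is not bad. By adjunction, the other negative curves with $K\cdot C-C^2<4$ are the $(-2)$-spheres and the curves with $C^2=-1$ and $K\cdot C=1$. The latter have arithmetic genus one, so $g\le1$, and they satisfy
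\[
u\cdot C=p(\mu+g-1)-\tfrac12+\sum m_i(\tfrac12-a_i).
\]
This is positive if $g=1$, since $\mu>\frac12$.

If $g=0$, they also satisfy $\sum m_i(p-m_i)=2p^2+p-1$, and $p\le3$ by Lemma \ref{degree}. So $p\in\{2,3\}$, and exactly $p+7$ of the $m_i$ lie strictly between $0$ and $p$. This is impossible for $k\le9$. Under Condition \ref{star}, any nine of the $a_i$ have sum less than $2\mu+\frac32$. So $u\cdot C>\frac12$ for $p=2$, and $u\cdot C>\mu-\frac12>0$ for $p=3$.

A horizontal $(-2)$-sphere exists only if $g=0$. By \cite{LW}, its class is a root of the system with simple roots $H-E_1-E_2-E_3$ and $E_i-E_{i+1}$. Its degree is its coefficient on $E_1-E_2$, so it is a positive root. Since $u$ is reduced, a bad root is supported on the connected diagram of zero-area simple roots which contains $E_1-E_2$. This diagram is empty if $j=1$, is the chain $E_1-E_2,\dots,E_{j-1}-E_j$ in type A, and is the diagram of $X_j$ in type E. For $j\le6$, the coefficient of $E_1-E_2$ in the highest root is one.
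\end{proof}

These exceptions occur in codimension two, so removing them changes the fundamental group. We exclude them first, by requiring certain exceptional curves to be irreducible. This is the role of the heavy configurations in \cite{LL}.

\begin{lma}\label{T}
There is an open set $\mT$ with $\mF^\circ\subset\mT\subset\mF$ and the following properties.

{\rm(a)} For $f\in\mT$, the bad curves form an admissible set, and each has $K\cdot C-C^2\ge4$.

{\rm(b)} Let $\mC$ be an admissible set of classes of non-positive area, possibly empty. Then $U(\mC)\cap\mT$ has a finite decomposition into sets $U(\mC')$ with $\mC'$ admissible.
\end{lma}

\begin{proof}
The inequality in (a) implies $K\cdot C>0$, so admissibility will follow from Lemma \ref{degree}. If $g>0$ or $j=1$, take $\mT=\mF$.

Otherwise we contract $E_k,\dots,E_{j+1}$ in turn, to get $X'=X_j$ with canonical class $K'$. At each stage the class is vertical and effective, so it contains a $(-1)$-curve. It has least area among the vertical exceptional classes, so it equals that curve.

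For (b), assume $U(\mC)\cap\mT\neq\emptyset$. It suffices to find a set $\mG$ of horizontal exceptional classes of $X'$ such that
\begin{equation}\label{G}
\deg\mC+\deg\mG\le3,\qquad U(\mC)\cap\mT=\{f\in U(\mC):\text{the classes in $\mG$ are irreducible on $X'$}\}.
\end{equation}
Indeed, we then partition this set by the classes of the proper transforms in $X$. In a limit these classes either stay the same or lose area, so the partition is a decomposition.

\smallskip
$\bullet$ \emph{Type A.} Let $\mT$ be the set where $E_1$ is irreducible on $X'$. Then $E_1-E_i$ is not effective for $2\le i\le j$, which gives (a). Off $\mT$, the horizontal component of $E_1$ on $X'$ has class $E_1-mF-\sum_{i\in S}E_i$, with $m\ge0$, $S\subset\{2,\dots,j\}$ and $(m,S)\ne(0,\emptyset)$. Its proper transform is bad, so $\mF^\circ\subset\mT$.

If $\deg\mC\le2$, take $\mG=\{E_1\}$. If $\deg\mC=3$, then Condition \ref{star} holds. For $f\in U(\mC)\setminus\mT$, the bad curve just found would belong to $\mC$, by Lemma \ref{degree}. Then $E_1$ would be reducible on all of $U(\mC)$. So $U(\mC)\subset\mT$, and we take $\mG=\emptyset$.

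\smallskip
$\bullet$ \emph{Type E.} Here $u$ pushes forward to $-K'/2$, so all vertical curves of $X'$ have $K'\cdot V<0$. Let $\mT$ be the set where every curve of degree one on $X'$ has $K'\cdot C<0$. It is open, contains $\mF^\circ$, and satisfies (a). A curve of degree two has class $-K'+sF+y$ with $y\perp K',F$. Its arithmetic genus is $1+s+y^2/2$, so $s\ge-1$ and $-K'\cdot C=K'^2+2s>0$. Hence on $\mT$ every exceptional class of $X'$ of degree at most two is irreducible.

Conversely, suppose that $-K'-F$ has an effective representative all of whose components are $K'$-negative. Any other curve $C$ of degree one has $(-K'-F)\cdot C\ge0$. So $f\in\mT$.

For $j=6,5,4$ the class $-K'-F$ is the following sum of exceptional classes:
\[
2H-E_2-\dots-E_6,\qquad (H-E_2-E_3)+(H-E_4-E_5),\qquad (H-E_2-E_3)+(H-E_2-E_4)+E_2 .
\]
If $\deg\mC\le1$, let $\mG$ consist of the horizontal summands. Otherwise $\deg\mC=2$, and $\mC$ is the horizontal part of every effective representative of $-K$. Since $k\le8$, there is one through a general point, and it must contain a regular fibre. So $-K'-F$ is the sum of the images of the curves in $\mC$ and of vertical curves. These are all $K'$-negative, because $U(\mC)$ meets $\mT$. Hence $U(\mC)\subset\mT$, and we take $\mG=\emptyset$.
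\end{proof}

\subsection{Removing the bad curves}
A bad curve can break into pieces which are not all bad, so the set of all bad curves need not give a decomposition. We order them instead by their \emph{slope} $u\cdot C/F\cdot C$.

\begin{thm}\label{fibred}
Under the assumptions of this section, $\mH^\circ\to\mF^\circ$ is a weak equivalence.
\end{thm}

\begin{proof}
We work in the pair $\mH\cap\mT\subset\mT$. This inclusion is a weak equivalence, by Lemma \ref{T}(b) for $\mC=\emptyset$, Proposition \ref{three} and Lemma \ref{compare}(c).

Let $s\le0$, and let $\mC$ be admissible with all slopes in $[s,0]$. Put
\[
V(\mC,s)=\{f\in U(\mC)\cap\mT:\text{every horizontal curve outside $\mC$ has slope $>s$}\}.
\]
Thus $V(\emptyset,0)=\mF^\circ$. For $f$ in the rest of $U(\mC)\cap\mT$, let $s'\le s$ be the least slope of a curve outside $\mC$, and let $\mD$ be the set of such curves with slope $s'$. Then $f\in V(\mC\cup\mD,s')$, and $\mC\cup\mD$ is admissible.

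We claim that these sets, preceded by $V(\mC,s)$, form a decomposition of $U(\mC)\cap\mT$. Only finitely many labels $(\mD,s')$ have $s'$ above a given bound, and $s'$ is locally bounded below. So consider a sequence with constant label converging to $f\in U(\mC)\cap\mT$. Each class in $\mD$ is effective for $f$. If one of its components has slope less than $s'$, this component is not in $\mC$, and the least slope drops. Otherwise all the components are horizontal with slope $s'$. They do not all lie in $\mC$, by uniqueness of the representative along the sequence. In this case $f$ has least slope $s'$, and the monoid generated by $\mC\cup\mD$ can only grow. This monoid determines $\mD$. Listing the labels by decreasing slope, and then by increasing monoid, proves the claim.

The set $U(\mC)\cap\mT$ is balanced, by Lemma \ref{T}(b) and Proposition \ref{three}. By descending induction on $\deg\mC$ and Lemma \ref{compare}(b), every $V(\mC,s)$ is balanced. In particular $\mF^\circ$ is balanced. Its complement in $\mT$ is decomposed into the sets $V(\mD,s')\cap U(\mD,N)$. These are open in $U(\mD,N)$, so they are strata of codimension at least $4$. Now apply Lemma \ref{compare}(d).
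\end{proof}

\section{The del Pezzo surface of degree two}

In this section we treat the remaining cases of Theorem \ref{main1}, namely $k\in\{7,8\}$ and $c_1=\dots=c_7=\frac13>c_8$. We write $d(\cdot,\cdot)$ for the spherical distance on $\CC P^1$.

\subsection{A family of almost complex cubic surfaces}\label{cubics}
Let $\ell\subset\CC P^1\times\CC P^1$ be the curve $q=0$, where $q=w^2-z$. Then $q\partial_w$ is a fibrewise holomorphic vector field with values in the line bundle $\mathcal O(1)$ of the $z$-sphere. Fix a smooth section $G(z,w)$ of the pull-back of $\Lambda^{0,1}\otimes\mathcal O(-1)$ which vanishes near $\ell$. For $s\in[0,1]$ and a smooth section $h(z)$ of $\Lambda^{0,1}\otimes\mathcal O(-1)$, consider the structure
\begin{equation}\label{eqG}
\partial w/\partial\bar z=q\,\big(sG(z,w)+h(z)\big).
\end{equation}
It is integrable near $\ell$, and integrable everywhere if $sG=0$.

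Choose $x=(x_1,\dots,x_5)\in(\CC P^1)^5$ such that the points $z_i=x_i^2$ are distinct, and put
\[
t=\min_{i\ne j}d(z_i,z_j).
\]
Blowing up the points $p_i=(z_i,x_i)\in\ell$ gives a smooth family of tamed almost complex manifolds $Y(s,h,x)\cong X_6$. The proper transform of $\ell$ has class $-K-F$. It follows that every curve on $Y$ has $-K\cdot C>0$. So the 27 exceptional classes are embedded, and they vary smoothly with $(s,h,x)$. We call them \emph{lines}. They are $\ell$, the ten components of the singular fibres, and sixteen sections disjoint from $\ell$.

Two lines meet at most once. At most three pass through a point, and in that case their classes add up to $-K$. Such an \emph{Eckardt point} lies either on $\ell$ and both components of a singular fibre, or on two sections and one fibre component.

\begin{lma}\label{offlines}
Let $Y\cong X_6$ be tamed, with $-K\cdot C>0$ for all curves, and integrable near a point $p$. The blow-up at $p$ has $-K\cdot C>0$ for all curves if and only if $p$ lies on no line. In that case, a further blow-up of size $c_8<\frac13$ creates no bad curve.
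\end{lma}

\begin{proof}
Let a curve have $-K\cdot C=e\ge1$ and multiplicity $m$ at the centre. Adjunction and the Hodge index inequality give $e^2/K^2-e+2\ge m(m-1)$. If $K^2=3$ and $m\ge e$, then $e=1$ and $C$ is a line. If $K^2=2$, then $m>e$ is impossible.
\end{proof}

\subsection{The estimate at an Eckardt point}
In the next proposition, all implied constants depend only on $G$. It is essential that they do not depend on $h$ or $x$.

\begin{prp}\label{eckardt}
For each $t_0>0$ there are a finite dimensional space $W$ of sections $h$ and a constant $M$ with the following property. Suppose that $t\ge t_0$, and that two of the sixteen sections of $Y(s,h,x)$ meet on a singular fibre. Then this condition is cut out transversally by the variations of $x$ and the variations $\dot h\in W$. It is preserved to first order by a variation with
\begin{equation}\label{bounds}
\dot s=-1,\qquad \dot h\in W,\quad \|\dot h\|\le M,\qquad \big|(\log d(z_i,z_j))^{\textstyle\cdot}\big|\lesssim1+|\log t|\quad\text{for all }i\ne j.
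\end{equation}
\end{prp}

\begin{proof}
Let the sections be $w_1(z)$ and $w_2(z)$, meeting over $z_5$. Put $q_\alpha=w_\alpha^2-z$. The two sections and a component of the fibre over $z_5$ add up to $-K$. So for each $i\le4$, exactly one of them passes through $p_i$. Put $\xi_i=x_i$ if it is $w_1$, and $\xi_i=-x_i$ if it is $w_2$. In $\CC P^1\times\CC P^1$ the sections meet only over $z_5$. There they are either transverse and off $p_5$, or simply tangent at $p_5$.

\smallskip
\noindent{\bf Step 1: the linearized equation.} We keep $x_5$ fixed and let $\dot h$ vanish near $z_5$. The quotient $\theta_\alpha=\dot w_\alpha/q_\alpha$ is a section of $\mathcal O(-1)$. If $w_\alpha$ passes through $p_i$, differentiating $w_\alpha(x_i^2)=x_i$ shows that $\theta_\alpha$ has a pole with residue $-\dot x_i$. From \eqref{eqG} we get
\begin{equation}\label{lin}
\db\theta_\alpha-s\,D_wG(q_\alpha\theta_\alpha)=\dot s\,G(z,w_\alpha)+\dot h-\pi\sum_{p_i\in w_\alpha}\dot x_i\,\delta_{z_i}.
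\end{equation}
The term of order zero is bounded, independently of $h$ and $x$. Up to a non-zero factor, the derivative of the Eckardt condition is
\[
\Lambda=\theta_1(z_5)-\theta_2(z_5).
\]

The operators in \eqref{lin} are invertible, since the bundle has degree $-1$. Each real component of $\theta_\alpha(z_5)$ is the pairing of the right side with a solution of the adjoint equation which has one simple pole, at $z_5$. By the similarity principle this solution has no zeros. It is $e^\psi$ times the standard meromorphic one, with $\psi$ uniformly bounded and uniformly H\"older. In particular its size is $\approx1/d(z,z_5)$.

\smallskip
\noindent{\bf Step 2: the distance between the sections.} Consider the section $\nu=(w_1-w_2)^2/q_1q_2$ of $\mathcal O(-2)$. The terms involving $h$ cancel in $\db\log\nu$, so this is bounded. The section $\nu$ has a double zero at $z_5$ and simple poles at $z_1,\dots,z_4$. Hence, for some number $c>0$,
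\begin{equation}\label{nu}
|\nu(z)|\approx\frac{c^2\,d(z,z_5)^2}{\prod_{i\le4}d(z,z_i)} .
\end{equation}

To bound $c$, put $z=y^2$ and consider the cross-ratio
\[
R(y)=\frac{(w_1-y)(w_2+y)}{(w_1+y)(w_2-y)},\qquad R(-y)=\frac1{R(y)},\qquad \frac{(R-1)^2}{R}=4z\nu .
\]
Again $h$ cancels, and $\db\log R$ is bounded. So $|R(y)|\approx\prod_{i\le4}d(y,\xi_i)/d(y,-\xi_i)$; the symmetry of $R$ fixes the constant. Relabel so that $\xi_1\ne0,\infty$. Inverting both coordinates if necessary, we may assume $|\xi_1|\le1$. Let $y\to\xi_1$, and use $d(y^2,z_i)\approx d(y,\xi_i)\,d(y,-\xi_i)$. Comparison with \eqref{nu} gives
\[
c\,d(z_1,z_5)\approx\prod_{i=2}^4d(\xi_1,-\xi_i).
\]
Let $r$ be the distance from $\xi_1$ to the set $\{-\xi_2,-\xi_3,-\xi_4,x_5,-x_5\}$. It follows that
\begin{equation}\label{r}
\min\{1,c\}\,d(z_1,z_5)\lesssim r .
\end{equation}

\smallskip
\noindent{\bf Step 3: the effect of $\dot s$.} Take $\dot s=-1$ and $\dot x=\dot h=0$. Then $\theta_1$ and $\theta_2$ are uniformly bounded. Their difference solves the equation for $\alpha=1$ with a right side of size $\lesssim d(w_1,w_2)\lesssim\min\{1,|\nu|^{1/2}\}$. Since
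\[
\int_{\CC P^1}\prod_{i\le4}d(z,z_i)^{-1/2}\lesssim1+|\log t| ,
\]
Step 1 and \eqref{nu} give
\begin{equation}\label{source}
|\Lambda|\lesssim\min\{1,c\}\,(1+|\log t|).
\end{equation}

\smallskip
\noindent{\bf Step 4: moving a cluster of fibres.} Fix a small $\epsilon>0$. There is $\rho\in\{\epsilon r,\dots,\epsilon^4r\}$ such that no $\xi_i$ lies at a distance in $[\rho/2,\rho]$ from $\xi_1$. Give all the $\xi_i$ within $\rho/2$ of $\xi_1$ a common velocity $v\in\CC$, and keep the others fixed. By the definition of $r$,
\begin{equation}\label{speed}
\big|(\log d(z_i,z_j))^{\textstyle\cdot}\big|\lesssim|v|/r\qquad\text{for all }i\neq j.
\end{equation}
Moreover, each moving point satisfies $d(z_i,z_1)\lesssim\epsilon\,d(z_1,z_5)$.

For the moment, let $\dot h$ be the sum of point masses which cancels the right side of \eqref{lin} for $\alpha=2$. Then $\theta_2=0$. By our choice of signs, the right side for $\alpha=1$ is $-\pi v\sum\delta_{z_i}$, summed over the moving points. For small $\epsilon$, the H\"older bound of Step 1 shows that these points contribute almost equally. Thus $v\mapsto\Lambda$ is a real linear isomorphism, with
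\begin{equation}\label{gain}
|\Lambda|\approx|v|/d(z_1,z_5).
\end{equation}
The adjoint solutions are equicontinuous at distance at least $t_0/2$ from $z_5$. So \eqref{gain} persists when each point mass is replaced by a nearby smooth bump from a fixed finite collection, depending on $t_0$. Let $W$ be the span of this collection.

This proves transversality. Now choose $v$ to cancel the contribution of $\dot s$. By \eqref{r}, \eqref{source} and \eqref{gain}, we have $|v|\lesssim r(1+|\log t|)$. Together with \eqref{speed}, this gives \eqref{bounds}.
\end{proof}

\subsection{The flow}

\begin{prp}\label{flow}
Let $G_\lambda$, $x_\lambda$ and $p_\lambda\in Y_\lambda(1,0,x_\lambda)$ depend continuously on $\lambda$ in a compact disc, with $p_\lambda$ off the lines. Then there is a continuous family $(h,x,p)_{\lambda,s}$, $s\in[0,1]$, equal to $(0,x_\lambda,p_\lambda)$ at $s=1$, such that the $z_i$ stay distinct and $p$ stays off the lines.
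\end{prp}

\begin{proof}
The constants in Proposition \ref{eckardt} are uniform in $\lambda$. The last inequality in \eqref{bounds} bounds the rate of change of $\log t$ by a linear function of $|\log t|$. By Gronwall's lemma, any motion which satisfies it, even with twice the constant, has $t\ge2t_0$ for unit time. Here $t_0>0$ depends only on the initial data. Choose $W$ and $M$ for this $t_0$.

Consider the total space of the family $Y_\lambda(s,h,x)$, over $h\in W$ and $t>t_0$. Near each of its points there is a vector field, tangent to the 27 lines, which satisfies \eqref{bounds} with doubled constants.
\begin{itemize}
\item If at most two lines pass through the point, they are transverse in $Y$, and we lift $-\partial_s$.
\item At an Eckardt point on $\ell$, none of the three lines depends on $s$, and we take $-\partial_s$.
\item At any other Eckardt point, the three lines are in general position in the total space, by Proposition \ref{eckardt}. The variation given there lifts to a vector tangent to their intersection. We extend it to a field tangent to each line.
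\end{itemize}
These fields can be taken continuous in $\lambda$ and smooth in the other variables. The conditions on them are convex, so a partition of unity gives a global field. Its trajectories from the initial data stay in a compact set for unit time, because $Y$ is compact. They never meet the lines, since the field is tangent to them.
\end{proof}

\begin{thm}\label{E7}
If $k\in\{7,8\}$ and $c_1=\dots=c_7=\frac13>c_8$, then every stratum $S$ of Lemma \ref{vertical} is sound.
\end{thm}

\begin{proof}
First let $k=7$. Every singular fibre consists of two $(-1)$-curves, so $S=\mA_u$. Take a family $J_{f_\lambda}$ as in Proposition \ref{normal}, and contract $E_7$. By Lemma \ref{offlines} we get a family of almost complex cubics with points $p_\lambda$ off the lines. We now bring it to the form \eqref{eqG}. The lines are regular curves, so they move only slightly when $f$ is cut off over small discs in the base, or changed by a small element of $\mH$.

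The line $\ell$ of class $-K-F$ is a double cover of the base with two branch values. We argue as in Step 4 of Proposition \ref{three}, on a minimal model, holding fixed the double cover $\ell\to\Sigma$ and the five blown-up points on $\ell$. This makes $f_\lambda$ fibrewise holomorphic near the two branch values, by a change of the kind just described which is trivial on $\partial D$.

Choose $h_\lambda\in\mH$ which equals $f_\lambda$ near these fibres and agrees with $f_\lambda$ along $\ell$, with $h_\lambda=0$ on $\partial D$. Take $J_{h_\lambda}$ as the new reference complex structure. Then $\ell$ is holomorphic and $f_\lambda$ vanishes on it. A $C^0$-small change makes $f_\lambda$ vanish near $\ell$.

Contract $E_3,\dots,E_6$ and $H-E_1-E_2$. We get an even Hirzebruch surface containing an irreducible curve of degree $2$ and square $4$. It must be $\CC P^1\times\CC P^1$. Over the disc we can choose coordinates continuously so that the curve is $z=w^2$. The family is now $Y_\lambda(1,0,x_\lambda)$, with $G_\lambda=0$ on $\partial D$.

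Apply Proposition \ref{flow}. Cut off $G_\lambda$ over a very small disc around the image of $p$. This changes nothing at $s=1$, and by compactness it keeps $p$ off the lines. Now blow up $p$, and trivialize the resulting smooth bundle over $D\times[0,1]$. By Lemma \ref{offlines} and Proposition \ref{NM}, we obtain a homotopy in $\mA_u$. It consists of integrable structures for $\lambda\in\partial D$ and for $s=0$, as required.

If $k=8$, we first contract $E_8$ to a point $p'$ of an almost complex $X_7$, on which all curves have $-K\cdot C>0$. The vertical type records which components of the singular fibres contain $p'$. Points of a given type form a fibre bundle over $D\times[0,1]$, so $p'$ can be carried along the homotopy. We also cut off $G_\lambda$ near the fibre of $p'$ and blow it up. By Lemma \ref{offlines} the result stays in $S$.
\end{proof}

\section{The homotopy type of \texorpdfstring{$Symp(X,\w)$}{Symp}}

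\subsection{Proof of Theorems \ref{main1} and \ref{main2} and Corollary \ref{dP}}
The cases $S^2\times S^2$ and $X_1$ are in \cite{AGK}. In all other cases the strata of Lemma \ref{vertical} are sound. This follows from Theorem \ref{E7} if $g=0$ and $c_7=\frac13$, and from Proposition \ref{normal} and Theorem \ref{fibred} otherwise. By Lemma \ref{compare}(c), $\mM_u\subset\mA_u$ is a weak equivalence. Lemma \ref{equiv} now gives both theorems.

For a monotone form, $\mM_u\hq\Diff_u$ is the homotopy type of the moduli orbifold of del Pezzo surfaces of the given degree. In degree $3$ this orbifold is aspherical (\cite{ACT}). In degree $2$ it is a $\ZZ_2$-gerbe over the moduli orbifold of non-hyperelliptic curves of genus $3$. The latter is covered by the complement of the hyperelliptic locus in Teichm\"uller space, which is homotopy equivalent to a wedge of circles (\cite{Ha}). So $BSymp(X,\w)$ is aspherical in both cases. Since $X$ is simply connected, $Ham(X,\w)$ is the identity component of $Symp(X,\w)$, and Corollary \ref{dP} follows. \qed

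\subsection{Proof of Theorem \ref{sharp}}
Four disjoint holomorphic sections have constant cross-ratio. In positive genus this makes them occur in smaller codimension among integrable structures than among all structures. We show that this discrepancy is visible in cohomology.

Split the twelve indices into four triples $I_1,\dots,I_4$. Put $C_j=B-\sum_{i\in I_j}E_i'$, and $C_S=\sum_{j\in S}C_j$ for $\emptyset\ne S\subset\{1,2,3,4\}$. Choose $\mu>\frac12$ and $a_i\le\frac14$, generic subject to $\sum_{i\in I_j}a_i=\mu$ for each $j$. The resulting class $u_0$ has positive square and is positive on the exceptional classes, so it is symplectic (\cite{LiLiu}). It satisfies $4\mu=\sum\varphi(a_i)$.

By genericity, the integral classes orthogonal to $u_0$ are the combinations of the $C_j$. By \eqref{adj}, which holds for every tamed $J$, and by adjunction in degree zero, only the $C_S$ among them can be represented by curves. The hyperplanes $A^\perp$ with $A^2+K\cdot A\ge-2$ are locally finite in the forward cone, because the orthogonal complement of a class in this cone is negative definite. So, by Proposition \ref{NM}, for $v$ near $u_0$ the space $\mA_v$ depends only on the signs of the numbers $v\cdot C_S$. Let $\mW$ be this space when all the signs are positive, and let $\mW_0$ be its integrable locus.

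For $J\in\mW$, the sets $S$ for which $C_S$ is represented by a curve are pairwise disjoint, since $C_S\cdot C_{S'}=-3|S\cap S'|$. Let $Z\subset\mW$ be the locus where they cover $\{1,2,3,4\}$. It is the closed set where $C_1+\dots+C_4$ is effective.

\smallskip
$\bullet$ Suppose that $\mM_v\subset\mA_v$ is a weak equivalence for all $v$ near $u_0$. Use the numbers $v\cdot C_j$ as coordinates. The hyperplanes $v\cdot C_S=0$ cut the affine space $\sum_jv\cdot C_j=-1$ into faces $\sigma$. Each face gives an open set $\mA_\sigma\subset\mW\setminus Z$, which equals $\mA_v$ for classes $v$ arbitrarily close to $u_0$.

For $J\notin Z$, the faces with $J\in\mA_\sigma$ fill a non-empty convex open set, so they form a contractible poset. By \cite[Theorem A.3.1]{Lu}, $\mW\setminus Z$ is the homotopy colimit of the $\mA_\sigma$, and likewise for the integrable loci. Hence both $\mW_0\subset\mW$ and $\mW_0\setminus Z\subset\mW\setminus Z$ are weak equivalences, and $Z$ is balanced.

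\smallskip
$\bullet$ On $Z$, the curves $C_S$ are disjoint, and they are embedded because equality holds in \eqref{adj}. So $Z$ is a finite union of submanifolds of real codimension $\sum_j(K\cdot C_j-C_j^2)=2(4g+8)$. Therefore
\[
H^i_Z(\mW;\ZZ_2)=0\qquad\text{for }i<2(4g+8).
\]

\smallskip
$\bullet$ Blow up $\Sigma_g\times\CC P^1$ at three general points on each of four constant sections. The class
\[
u_0=\mu F+\tfrac14\sum C_j+\sum(\tfrac14-a_i)E_i'
\]
is nef on this surface, which therefore lies in $Z\cap\mW_0$. It has no non-zero holomorphic vector field, so its Kuranishi space has dimension $-\chi(T_X)=6g+18$. The surfaces of this kind depend on $3g-3+12+1$ parameters: the curve, the points and the cross-ratio. So $Z\cap\mW_0$, which is analytic in the Kuranishi charts, has least complex codimension $e\le3g+8$. The fundamental class of its part of codimension $e$ shows that
\[
H^{2e}_{Z\cap\mW_0}(\mW_0;\ZZ_2)\ne0 .
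\]

Since $g\ge1$, we have $e<4g+8$, so $Z$ is not balanced. This contradiction and Lemma \ref{equiv} prove the theorem. \qed

\subsection{A remark on degree one}

\begin{rmk}\label{E8}
Our arguments do not cover the monotone $X_8$. In the setting of Section 4 one would have to move two points on the cubic surface. Some of the incidence conditions to be preserved then involve five or six horizontal curves. Step 4 of Proposition \ref{eckardt} depends on moving a point which lies on exactly one of the curves in question, and such a point need no longer exist. We do not know whether $\mI_\w$ is weakly contractible in this case, or for all rational surfaces with $c_1(X)\cdot[\w]>0$.
\end{rmk}

\begin{thebibliography}{ALLP}

\bibitem[AGK]{AGK} M. Abreu, G. Granja and N. Kitchloo, \emph{Compatible complex structures on symplectic rational ruled surfaces}, Duke Math. J. 148 (2009).

\bibitem[AM]{AM} M. Abreu and D. McDuff, \emph{Topology of symplectomorphism groups of rational ruled surfaces}, J. Amer. Math. Soc. 13 (2000).

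\bibitem[ACT]{ACT} D. Allcock, J. Carlson and D. Toledo, \emph{Orthogonal complex hyperbolic arrangements}, Contemp. Math. 312 (2002).

\bibitem[AE]{AE} S. Anjos and S. Eden, \emph{The homotopy Lie algebra of symplectomorphism groups of 3-fold blow-ups of $(S^2\times S^2,\sigma_{std}\oplus\sigma_{std})$}, arXiv:1702.03572.

\bibitem[AKP]{AKP} S. Anjos, J. K\c{e}dra and M. Pinsonnault, \emph{Embedding more than 8 symplectic balls in $\CC P^2$}, arXiv:2605.24161.

\bibitem[ALP]{ALP} S. Anjos, F. Lalonde and M. Pinsonnault, \emph{The homotopy type of the space of symplectic balls in rational ruled 4-manifolds}, Geom. Topol. 13 (2009).

\bibitem[ALLP]{ALLP} S. Anjos, J. Li, T.-J. Li and M. Pinsonnault, \emph{Stability of the symplectomorphism groups of rational surfaces}, arXiv:1911.00961.

\bibitem[AP]{AP} S. Anjos and M. Pinsonnault, \emph{The homotopy Lie algebra of symplectomorphism groups of 3-fold blow-ups of the projective plane}, Math. Z. 275 (2013).

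\bibitem[BL]{BL} O. Buse and J. Li, \emph{Chambers in the symplectic cone and stability of symplectomorphism group for ruled surface}, arXiv:2202.06795.

\bibitem[CP]{CP} F. Campana and T. Peternell, \emph{Algebraicity of the ample cone of projective varieties}, J. Reine Angew. Math. 407 (1990).

\bibitem[Ee]{Ee} J. Eells, \emph{Alexander--Pontrjagin duality in function spaces}, Proc. Sympos. Pure Math. 3 (1961).

\bibitem[Ev]{Ev} J. D. Evans, \emph{Symplectic mapping class groups of some Stein and rational surfaces}, J. Symplectic Geom. 9 (2011).

\bibitem[Fe]{Fe} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem[Gr]{Gr} M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985).

\bibitem[Ha]{Ha} R. Harris, \emph{The kernel of the monodromy of the universal family of degree $d$ smooth plane curves}, Proc. Amer. Math. Soc. 149 (2021).

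\bibitem[Ku]{Ku} M. Kuranishi, \emph{Deformations of compact complex manifolds}, Presses de l'Universit\'e de Montr\'eal, 1971.

\bibitem[LM]{LM} F. Lalonde and D. McDuff, \emph{The classification of ruled symplectic 4-manifolds}, Math. Res. Lett. 3 (1996).

\bibitem[LP]{LP} F. Lalonde and M. Pinsonnault, \emph{The topology of the space of symplectic balls in rational 4-manifolds}, Duke Math. J. 122 (2004).

\bibitem[LL]{LL} J. Li and T.-J. Li, \emph{Symplectic $(-2)$-spheres and the symplectomorphism group of small rational 4-manifolds}, Pacific J. Math. 304 (2020).

\bibitem[LLW]{LLW} J. Li, T.-J. Li and W. Wu, \emph{Symplectic Torelli groups of rational surfaces}, arXiv:2212.01873.

\bibitem[LiLiu]{LiLiu} T.-J. Li and A.-K. Liu, \emph{Uniqueness of symplectic canonical class, surface cone and symplectic cone of 4-manifolds with $b^+=1$}, J. Differential Geom. 58 (2001).

\bibitem[LW]{LW} T.-J. Li and W. Wu, \emph{Lagrangian spheres, symplectic surfaces and the symplectic mapping class group}, Geom. Topol. 16 (2012).

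\bibitem[LZ]{LZ} T.-J. Li and W. Zhang, \emph{$J$-holomorphic curves in a nef class}, Int. Math. Res. Not. (2015).

\bibitem[Lu]{Lu} J. Lurie, \emph{Higher algebra}, 2017.

\bibitem[Mc1]{Mc1} D. McDuff, \emph{From symplectic deformation to isotopy}, in: Topics in symplectic 4-manifolds, International Press, 1998.

\bibitem[Mc2]{Mc2} D. McDuff, \emph{Symplectomorphism groups and almost complex structures}, in: Essays on geometry and related topics, Enseignement Math., 2001.

\bibitem[Me]{Me} L. Meersseman, \emph{The Teichm\"uller and Riemann moduli stacks}, J. \'Ec. polytech. Math. 6 (2019).

\bibitem[Pi]{Pi} M. Pinsonnault, \emph{Maximal compact tori in the Hamiltonian group of 4-dimensional symplectic manifolds}, J. Mod. Dyn. 2 (2008).

\bibitem[Se]{Se} P. Seidel, \emph{Lectures on four-dimensional Dehn twists}, Lecture Notes in Math. 1938, Springer, 2008.

\bibitem[ST]{ST} B. Siebert and G. Tian, \emph{On the holomorphicity of genus two Lefschetz fibrations}, Ann. of Math. 161 (2005).

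\bibitem[Si]{Si} J.-C. Sikorav, \emph{The gluing construction for normally generic $J$-holomorphic curves}, Fields Inst. Commun. 35 (2003).

\bibitem[Su]{Su} D. Sullivan, \emph{Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. 36 (1976).

\bibitem[We]{We} M. Weiss, \emph{What does the classifying space of a category classify?}, Homology Homotopy Appl. 7 (2005).

\bibitem[Z1]{Z1} W. Zhang, \emph{The curve cone of almost complex 4-manifolds}, Proc. London Math. Soc. 115 (2017).

\bibitem[Z2]{Z2} W. Zhang, \emph{Moduli space of $J$-holomorphic subvarieties}, Selecta Math. 27 (2021).

\end{thebibliography}
\end{document}
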